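\documentclass[11pt]{amsart}
\usepackage{geometry,amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}
\newcommand{\ddc}{dd^c}
\newcommand{\ID}{\mathbb D}
\newcommand{\IC}{\mathbb C}
\newcommand{\CC}{\mathcal C}
\newcommand{\CL}{\mathcal L}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\PSH}{PSH}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Rm}{Rm}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\inj}{inj}
\DeclareMathOperator{\av}{av}

\title{Polynomial estimates for degenerating Calabi--Yau metrics}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the Ricci-flat K\"ahler metrics on a compact Calabi--Yau manifold degenerate at most polynomially as their class approaches the boundary of the K\"ahler cone, uniformly on every cone spanned by finitely many semiample classes. The estimates hold on the whole manifold and allow collapsing at several independent rates. For projective K3 surfaces, and more generally under the cone conjecture with semiample generators, the curvature in any ample integral class is therefore bounded by a power of its degree. For a Calabi--Yau fibration, we also obtain a second order estimate that is uniform in the collapsing parameter and polynomial in the distance to the singular fibers.
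\end{abstract}

\maketitle

\section{Introduction}

Let $(X,\omega_X)$ be a Calabi--Yau manifold of dimension $n$, that is, a compact K\"ahler manifold with $c_1(X)=0$ in $H^2(X,\mathbb R)$. By Yau's theorem \cite{Yau78}, every K\"ahler class $\alpha$ contains a unique Ricci-flat K\"ahler metric $\omega_\alpha$. The behavior of $\omega_\alpha$ near the boundary of the K\"ahler cone has been studied at length, see the survey \cite{Tos25}. The basic case is $\alpha=[\theta+t\omega_X]$ with $t\to0$, where $\theta$ is {\it semiample}, meaning that it is the pullback of a K\"ahler form by a holomorphic map to a compact complex space. Away from the singular fibers of this map, the metrics are now well understood \cite{Tos09,Tos10,TWY18,HT25}.

Much less is known near the singular fibers. Precise descriptions exist for special geometries, such as elliptic K3 surfaces \cite{GW00,CVZ20} and fibrations over curves with mildly singular fibers \cite{Li19,Li21}. For a general fibration, the only global bound on the metric known to us is the bound $e^{C/t}$ given by Yau's second order estimate. Writing $\alpha\le\alpha'$ when $\alpha'-\alpha$ is nef, we have the following problem.

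\medskip
\noindent{\bf Problem.} Suppose that
\begin{equation}\label{eq:t}
t[\omega_X]\le\alpha\le[\omega_X],\qquad 0<t\le\tfrac12 .
\end{equation}
Are $\omega_\alpha$ and its curvature bounded on all of $X$ by a power of $1/t$?
\medskip

For finite time singularities of the K\"ahler--Ricci flow, a polynomial bound on the metric was recently obtained by Jian and Song \cite[Proposition 3.1]{JS26}. It rests on their Type I scalar curvature estimate, and hence on Perelman's noncollapsing, which has no counterpart here.

In this paper, we solve the problem for all degenerations within a finitely generated cone of semiample classes. There is no assumption on the singular fibers or on the bases, and $X$ need not be projective.

\begin{thm}\label{thm:main}
Let $X$ be a Calabi--Yau manifold, and let $\CC\subset H^{1,1}(X,\mathbb R)$ be the convex cone spanned by the classes of finitely many semiample forms. There are constants $N,N_j$ such that, for every $\alpha\in\CC$ satisfying \eqref{eq:t}, we have on all of $X$
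\[
t^N\omega_X\le\omega_\alpha\le t^{-N}\omega_X,\qquad
|\nabla^j\Rm(\omega_\alpha)|\le t^{-N_j},\qquad
\inj(\omega_\alpha)\ge t^N .
\]
\end{thm}

For example, let $X$ be a smooth anticanonical divisor in a Fano manifold of dimension at least four. Its nef cone is that of the ambient manifold \cite{Kol91}, so the theorem covers the entire K\"ahler cone. A power of $1/t$ cannot be avoided, since a rational curve of area $t$ forces $\sup|\Rm|\ge c/t$ by the Gauss--Bonnet formula.

When the nef cone is not polyhedral, one can use automorphisms as in the Morrison--Kawamata cone conjecture.

\begin{cor}\label{cor:degree}
Let $X$ be a projective Calabi--Yau manifold. Suppose that its ample cone is covered by the ${\rm Aut}(X)$-translates of a cone spanned by finitely many semiample line bundles. Then there are $C,N$ such that, for every ample line bundle $\CL$, the Ricci-flat metric in $c_1(\CL)$ satisfies
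\[
|\Rm|+\inj^{-1}\le C\,(\CL^n)^N .
\]
\end{cor}

The hypothesis holds for all projective K3 surfaces \cite{Ste85}, and for all projective hyperk\"ahler manifolds of ${\rm K3}^{[m]}$ type or generalized Kummer type \cite{MY15,Mat17}.

For a single fibration we can say more. Let $f:X\to Y$ be a surjective holomorphic map with connected fibers onto a normal compact K\"ahler space of positive dimension, and let $\theta=f^*\omega_Y$. Let $D\subset Y$ consist of the singular points of $Y$ and the critical values of $f$, and put $\sigma=\dist(f(\cdot),D)$. Tosatti's second order estimate \cite{Tos10} is uniform in $t$, but doubly exponential in a power of $1/\sigma$. We show that the dependence is polynomial.

\begin{thm}\label{thm:weight}
Let $X$ be Calabi--Yau, and let $\omega_t$ be the Ricci-flat metric in $[\theta+t\omega_X]$. There are $C,N$ such that, for $0<t\le1$, we have on all of $X$
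\[
C^{-1}(\sigma+t)^N(\theta+t\omega_X)\le\omega_t\le C(\sigma+t)^{-N}(\theta+t\omega_X),
\qquad |\Rm(\omega_t)|\le \frac{C}{t\,(\sigma+t)^N}.
\]
\end{thm}

The metric bound in Theorem \ref{thm:main} is a special case of an estimate under a lower Ricci bound. We call a semiample form $\theta$ {\it admissible} if $\Ric(\Omega)\ge-A\theta$ for some smooth volume form $\Omega$ and some constant $A$. This is automatic if $c_1(X)$ contains a semipositive form.

\begin{thm}\label{thm:ricci}
Let $X$ be a compact K\"ahler manifold, let $\CC$ be spanned by the classes of finitely many admissible semiample forms, and let $a\ge1$. There is $N$ with the following property. If $\alpha\in\CC$ satisfies \eqref{eq:t}, and $\omega\in\alpha$ is a K\"ahler metric with
\[
\Ric(\omega)\ge-t^{-a}\omega-a\omega_X,\qquad \omega^n\le t^{-a}\omega_X^n,
\]
then $t^N\omega_X\le\omega\le t^{-N}\omega_X$.
\end{thm}

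In particular, on a Fano manifold, the solutions of Calabi's problem with a fixed Ricci form satisfy a polynomial second order estimate over the whole K\"ahler cone. Our exponents are not explicit. Apart from Corollary \ref{cor:degree}, we do not treat boundary classes that are not semiample.

The main step is Theorem \ref{thm:C0}. In the class $[\theta+t\omega_X]$, it says that the potential lies within $Ct|\log t|$ of a $\theta$-plurisubharmonic function. To prove it we show that a certain envelope has small oscillation at a polynomial scale. On a manifold this can be done with the Kiselman--Legendre transform, as in \cite{DDG+14}. Here the base is singular, and transforming on a resolution creates a small logarithmic pole. We remove the pole by an $L^2$ estimate, much as small poles are absorbed in the Kawamata--Shokurov base point free theorem. We also need a Skoda inequality on degenerating fibers, Theorem \ref{thm:skoda}. For related estimates over a one-dimensional base, see \cite{DGG23,Li24,Cao26}.

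\section{Preliminaries}

We write $\ddc=\sqrt{-1}\partial\bar\partial$. Manifolds are connected and complex spaces are reduced. A K\"ahler form on a complex space is given by local potentials that extend to smooth strictly plurisubharmonic (psh) functions in local embeddings, and that differ locally by real parts of holomorphic functions. The constants $C,N$ depend only on the fixed data and may change from line to line. We write $\av$ for a mean value. {\it Skoda's inequality} states that on a compact K\"ahler manifold $(M,\omega)$ there is $\kappa>0$ with $\int_Me^{\kappa(\sup u-u)}\le C$ for all $u\in\PSH(\omega)$.

On each compact complex space we fix a subanalytic distance of diameter at most $1/2$, locally bi-Lipschitz to the Euclidean distance in local embeddings. Balls $B(y,r)$ are closed, and the distance to the empty set is $1/2$.

\subsection{Subanalytic estimates}
{\it Definable} means globally subanalytic, in finitely many charts. We use the following facts.

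\begin{itemize}
\item[(S1)] In a definable family the number of connected components is bounded, and lying in the same component is a definable relation. In a bounded definable family of sets of dimension at most $j$, the $j$-volumes are bounded. If the sets are nowhere dense, their $\eps$-neighborhoods have volume at most $C\eps$. See \cite{DM96,YC04}.
\item[(S2)] A definable function on a compact definable set $Z$ is continuous off a closed definable subset of smaller dimension. If $Z'\subset Z$ is closed and definable, a locally bounded definable function on $Z\setminus Z'$ is at most $\dist(\cdot,Z')^{-C}$ (the \L ojasiewicz inequality). See \cite{DM96}.
\item[(S3)] Let $A(y,r)$ be definable on $Y\times(0,1)$. There are an integer $p\ge1$ and definable functions $b$ and $0<\eta\le1/2$ on $Y$ such that
\[
A(y,\eta(y)\zeta^p)=b(y)\zeta^{j(y)}G_y(\zeta)\qquad(0<\zeta\le1).
\]
Here $j(y)$ lies in a finite set of integers, and $G_y$ is holomorphic on $|\zeta|\le1$ with $|G_y-1|\le1/2$. The same $p,\eta$ can be used for finitely many functions. This is the preparation theorem \cite{LR97} on the cells adjacent to $r=0$.
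\item[(S4)] The volume of the members of a definable family is, where finite, a polynomial in definable functions and their logarithms \cite{CLR00}.
\end{itemize}

\begin{lem}\label{lem:net}
Let $\Lambda$ be a definable function on a compact complex space $Y$, and let $N\ge1$. There is $N'$ such that, for all $K\ge2$ and $y\in Y$, there are $y_0\in Y$ and $K_0\in[K,K^{N'}]$ with $\Lambda(y_0)\le K_0$ and $\dist(y,y_0)\le K_0^{-N}$.
\end{lem}

\begin{proof}
By (S2) there are closed sets $Y=Z_0\supset\dots\supset Z_l=\varnothing$, with $Z_{l-1}\neq\varnothing$, and $C\ge1$ such that $\Lambda\le\dist(\cdot,Z_{i+1})^{-C}$ on $Z_i\setminus Z_{i+1}$. Put $R_l=K$ and $R_i=(2R_{i+1}^N)^C$. Take the largest $i<l$ with $\dist(y,Z_i)\le R_i^{-N}$, and a nearest point $y_0\in Z_i$. Then $\dist(y_0,Z_{i+1})\ge R_{i+1}^{-N}/2$, so $K_0=R_i$ works.
\end{proof}

\begin{lem}\label{lem:tube}
Let $g:M\to Y$ be a surjective holomorphic map from a compact manifold, and put $T(y,r)=g^{-1}(B(y,r))$. Let $\mu$ be a finite measure on $M$ whose density is bounded below by a positive constant and is comparable to a definable function. There are $N$, a definable function $\Lambda\ge2$, and numbers $q(y)\in[0,\dim M]$ such that:
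\begin{enumerate}
\item $T(y,(\delta/\Lambda(y))^N)$ lies in the $\delta$-neighborhood of $g^{-1}(y)$ for $0<\delta\le1$;
\item $\mu(T(y,r))\le\Lambda(y)r^{2q(y)}|\log r|^N$ for $r\le1/2$, and $\liminf_{r\to0}r^{-2q(y)}\mu(T(y,r))>0$.
\end{enumerate}
\end{lem}

\begin{proof}
For (1), apply (S3) to $\max_{x\in T(y,r)}\dist(x,g^{-1}(y))$. This tends to zero with $r$, so $b(y)=0$ or $j(y)\ge1$.

For (2), we may assume that the density is definable. By (S4) and (S3),
\[
\mu\bigl(T(y,\eta(y)\zeta^p)\bigr)=\zeta^{-j_0}\sum_{l=0}^N G_{l,y}(\zeta)(\log\zeta)^l ,
\]
where the $G_{l,y}$ are holomorphic on $|\zeta|\le1$ and bounded by a definable function of $y$. Define $q(y)$ so that $j_0+2pq(y)$ is their least order of vanishing at $0$. The lower bound follows from the leading term, and the upper bound for $r\le\eta(y)$ follows from the Schwarz lemma. Here $0\le q(y)\le\dim M$, because $\mu$ is finite and $T(y,r)$ contains a ball of radius $r/C$. Enlarging $\Lambda$ by a power of $1/\eta$ covers the range $r\ge\eta(y)$.
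\end{proof}

\subsection{Plurisubharmonic functions}
The first lemma is the Alexandrov--Bakelman--Pucci argument of B\l ocki \cite{Blo05}.

\begin{lem}\label{lem:abp}
Near the closed unit ball of $\IC^n$, let $\omega=\chi+\beta+\ddc\Phi$ be K\"ahler, where $\chi$ is smooth and closed. Suppose that $\beta\ge\eps\,\ddc|z|^2$ and $\omega^n\le\eps^{-1}(\ddc|z|^2)^n$, with $0<\eps\le1$. Let $\psi$ be $\chi$-psh, and suppose that $\Phi-\psi$ attains its minimum $m<\infty$ at $0$. Then $\{\Phi-\psi\le m+1\}$ has measure at least $c_n\eps^{2n+2}$.
\end{lem}

\begin{proof}
Take smooth $\chi$-psh functions $\psi_j\downarrow\psi$ near the ball, and put $w_j=\Phi-\psi_j+\eps|z|^2$. Then $w_j(0)\le m$, while $w_j\ge m+\eps/2$ on the unit sphere for large $j$, by lower semicontinuity. Hence every real linear function of norm less than $\eps/4$ is the slope of a supporting plane of $w_j$ at an interior point. At such points $w_j\le m+1$, $D^2w_j\ge0$ and $\ddc w_j\le\omega$. Thus
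\[
\det D^2w_j\le C\bigl(\det (w_j)_{k\bar l}\bigr)^2\le C\eps^{-2}
\]
there. By the area formula, $\{\Phi-\psi_j\le m+1\}$ has measure at least $c_n\eps^{2n+2}$. These sets decrease to the required set.
\end{proof}

We write $u_\delta(x)=\sup_{B(x,\delta)}u$.

\begin{lem}\label{lem:sup}
Let $(M,\omega)$ be a compact K\"ahler manifold. If $u\in\PSH(R\omega)$ and $|u|\le R$, then $\int_M(u_\delta-u)\le CR\sqrt\delta$.
\end{lem}

\begin{proof}
Work in a chart, and add $CR|z|^2$ to make $u$ psh. Let $\bar u(x)$ be its mean over the ball of radius $\sqrt\delta$ about $x$. If $|x-x'|\le C\delta$, then $u(x')\le\bar u(x')\le\bar u(x)+CR\sqrt\delta$. By Fubini's theorem, the integral of $\bar u-u\ge0$ against a fixed cutoff function is at most $CR\sqrt\delta$.
\end{proof}

By {\it charts} on a compact K\"ahler space $(Z,\omega_Z)$ we mean finitely many closed embeddings $F_\nu$ of small open sets into balls $\{|z|<5\}$, such that the sets $\{|F_\nu|<1\}$ cover $Z$.

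\begin{lem}\label{lem:glue}
Let $g:M\to Z$ be a holomorphic map from a manifold, and write $F_\nu$ also for $F_\nu\circ g$. Let $w_\nu$ be $\chi$-psh near $\{|F_\nu|\le3\}$, with $w_\nu\le w_{\nu'}+A$ on the overlaps of these sets. Then there is $w\in\PSH(\chi+CA\,g^*\omega_Z)$ with $w_\nu-9A\le w\le w_\nu+A$ on $\{|F_\nu|\le3\}$.
\end{lem}

\begin{proof}
Take the maximum of $w_\nu-A|F_\nu|^2$ over the indices with $|F_\nu|\le3$. A term with $|F_\nu|\ge2$ is dominated by any term with $|F_{\nu'}|<1$. So $w$ is locally a finite maximum of $(\chi+CA\,g^*\omega_Z)$-psh functions.
\end{proof}

\section{Skoda's inequality on degenerating fibers}

In this section, $g:M\to Z$ is a surjective holomorphic map from a compact K\"ahler manifold $(M,\omega)$. Let $D\subsetneq Z$ be an analytic subset containing the singular points and the critical values. Put $\sigma=\dist(\cdot,D)$, $M_y=g^{-1}(y)$ and $d=\dim M-\dim Z$.

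\begin{thm}\label{thm:skoda}
There are $\kappa,C>0$ such that, for every $y\notin D$, every connected component $V$ of $M_y$, and every $u\in\PSH(V,\omega)$ with $\sup u=0$,
\[
\int_Ve^{-\kappa u}\omega^d\le\sigma(y)^{-C}.
\]
\end{thm}

We may assume $d\ge1$. The fibers over $Z\setminus D$ all have the same volume. We will present them locally as branched covers, and compare the sheets along curves.

\subsection{Boxes}
Let $\ID$ be the unit disc. A {\it box} is a unit polydisc $P\subset M$ in coordinates $(z',w,\zeta)$ defined near $\bar P$, where $z'\in\IC^{d-1}$ and $w\in\IC$. We use maximum norms, and put $p=(z',w)$. The box is {\it adapted} to $y\notin D$ if:
\begin{itemize}
\item $M_y\cap P\subset\{|\zeta|\le1/2\}$, so that $p:M_y\cap P\to\ID^d$ is a finite branched cover;
\item the branch locus of this cover lies in $\{|w|\le1/2\}$.
\end{itemize}
A finite family of boxes is adapted to $y$ if each box is, and the closed half boxes $\frac12\bar P$ cover $M_y$. These conditions are definable. They are closed in $Z\setminus D$, by the continuity of the fibers and Hurwitz's theorem.

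\begin{lem}\label{lem:boxes}
There are finitely many finite families of boxes such that, for each $y\notin D$, one of them is adapted to $y$.
\end{lem}

\begin{proof}
We only use boxes obtained from a fixed finite atlas by affine changes with rational real and imaginary parts. There are countably many finite families of these. By a diagonal argument, it suffices to find one family adapted to a subsequence of any given sequence $y_j$.

By Bishop's theorem, we may assume that $M_{y_j}$ converges to an analytic set $A$ of pure dimension $d$. Cover $A$ by finitely many boxes with $A\cap\bar P\subset\{|\zeta|<1/2\}$. In each of them, the branch loci are hypersurfaces of bounded volume by (S1). So we may assume that they converge to a hypersurface $B$, possibly empty.

Let $x\in A$ lie in one of these boxes. Change $(z',w)$ linearly so that the $w$-line through $p(x)$ meets $B$ in a discrete set. Shrink the box about $x$, first in $\zeta$, then in $w$, and then in $z'$. We obtain a box whose open half contains $x$, and on whose closure $A$ and $B$ satisfy both conditions strictly. All these changes can be taken rational. Finitely many such half boxes cover $A$, and this family is adapted to $y_j$ for large $j$.
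\end{proof}

From now on we fix a family and consider only those $y$ to which it is adapted. A {\it piece} is a connected component $W$ of $M_y\cap P$, for a box $P$ of the family. By (S1), the number of pieces and their degrees are bounded. Over $\ID^{d-1}\times\{|w-3/4|<1/4\}$, a piece splits into disjoint graphs, which we call its {\it sheets}. Put $\ID_0=\{|w-3/4|<1/8\}$.

\begin{lem}\label{lem:sheets}
There are $c,C>0$ with the following property. For each $y$ and $P$ there is a ball $B'\subset\frac12\ID^{d-1}$ of radius $c$ such that, with $\Pi=B'\times\ID_0$,
\[
|\av_\Pi v_i-\av_\Pi v_j|^2\le C\,|\log\sigma(y)|\int_W|\nabla v|^2\omega^d .
\]
Here $W$ is any piece in $P$, $v$ is any function of Sobolev class $W^{1,2}$ on it, and $v_i,v_j$ are its restrictions to two sheets.
\end{lem}

\begin{proof}
If $d=1$, the variable $z'$ is absent in what follows. Let $S_{z'}\subset\ID$ be the set of branch points on $\{z'\}\times\ID$. It is compact and analytic, hence finite, and its cardinality is bounded by (S1). For $s\ge8$ put
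\[
G(z',s)=\{w:|w|\le7/8,\ \dist(w,S_{z'})\ge1/s\}.
\]
Call $s$ {\it good} for $y$ if there is a closed ball $B'\subset\frac12\ID^{d-1}$ of radius $c$ such that, for all $z'\in B'$, any two sheets of the same piece are joined by a path lying over $\{z'\}\times G(z',s)$.

{\bf Step 1. Good values exist.} Outside a proper analytic set $\Sigma_y\subset\ID^{d-1}$, the points of $S_{z'}$ move without collisions. Remove from a piece $W$ the preimages of the branch locus and of $\Sigma_y\times\ID$. The remainder is connected, and it is a fiber bundle over $\ID^{d-1}\setminus\Sigma_y$. Each component of a fiber meets a sheet, and the sheets provide global sections. So the monodromy on the components is trivial, and the fibers are connected.

The sets $\Sigma_y$ form a definable family. By (S1), if $c$ is small, independently of $y$, then some ball $B'$ of radius $c$ avoids $\Sigma_y$. For large $s$ and all $z'\in B'$, the set $G(z',s)$ is a deformation retract of $\ID\setminus S_{z'}$. Such an $s$ is good.

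{\bf Step 2. The value $s=\sigma(y)^{-C}$ is good.} The infimum of the good values is definable by (S1). By (S2), it suffices to show that it is locally bounded. Let $y\to y_0\notin D$, and let $s_0$ be good for $y_0$. The sheets of $M_y$ converge to those of $M_{y_0}$. If two sheets belong to one piece of $M_y$, Step 1 joins them within a fixed compact subset of $P$. Taking a Hausdorff limit, their limits belong to one piece of $M_{y_0}$. The paths over $G(z',s_0)$ joining these limits deform to $M_y$. They lie over $G(z',2s_0)$ for $y$ near $y_0$, since limits of branch points are branch points. Hence $2s_0$ is good near $y_0$.

{\bf Step 3. The estimate.} Fix $z'\in B'$ and a Whitney decomposition of $\ID\setminus S_{z'}$ into dyadic squares. At most $C\log s$ squares meet $G(z',s)$, since there are boundedly many of each size. Two sheets are therefore joined by a chain of at most $C\log s$ distinct lifted squares, with consecutive squares adjacent.

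By the scale invariant Poincar\'e inequality in the plane, the means of $v$ on adjacent squares differ by at most $C$ times the square root of its Dirichlet energy on slightly enlarged squares. These enlargements have bounded overlap. By Cauchy--Schwarz, the squared difference of the means of $v_i$ and $v_j$ over $\{z'\}\times\ID_0$ is at most $C\log s$ times the energy of $v$ on the slice. Now integrate over $z'\in B'$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:skoda}}
Put $\ell=|\log\sigma(y)|$. In each box write $\omega=\ddc h$ with $-C\le h\le0$, so that $\tilde u=u+h\le0$ is psh. We repeatedly use the following consequence of the submean inequality. If a nonpositive psh function on a fixed domain is at least $-b$ somewhere on a fixed compact set, then its $L^1$ norm on any fixed compact set is at most $Cb$.

We first claim that, for a piece $W\subset V$ in a box $P$ and for $b\ge\ell$,
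\begin{equation}\label{eq:piece}
\sup_{W\cap\frac34P}u\ge-b\quad\Longrightarrow\quad\int_{W\cap\frac34P}(-u)\,\omega^d\le Cb .
\end{equation}
The maximum of $\tilde u$ on the fibers of $p|_W$ is psh on $\ID^d$, so it is at least $-Cb$ somewhere on $\Pi$. Hence one sheet satisfies $\av_\Pi(-u_1)\le Cb$. For $v=\max(u,-\lambda)$, integration by parts gives
\[
\int_V|\nabla v|^2\omega^d\le C\int_V(-v)(\omega+\ddc v)\wedge\omega^{d-1}\le C\lambda .
\]
By Lemma \ref{lem:sheets}, every sheet satisfies $\av_\Pi(-v_i)\le C(b+\sqrt{\lambda\ell})$. This is less than $\lambda$ when $\lambda$ is a large fixed multiple of $b$. Then each $u_i$ exceeds $-\lambda$ somewhere on $\Pi$, and so $\av_\Pi(-u_i)\le Cb$.

The trace $T=p_*(\tilde u|_W)$, obtained by summing over the fibers of $p$, is psh on $\ID^d$. We conclude that its $L^1$ norm on $0.9\,\ID^d$ is at most $Cb$. Let $H$ be the trace of the squared Euclidean norm of $(z',w,\zeta)$. It is psh and uniformly bounded, and $p_*\omega^d\le C(\ddc H)^d$ off the branch locus. Since $T\circ p\le u$, the Chern--Levine--Nirenberg inequality gives
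\[
\int_{W\cap\frac34P}(-u)\,\omega^d\le C\int_{\frac34\ID^d}(-T)(\ddc H)^d\le Cb .
\]
This proves \eqref{eq:piece}.

Suppose that $W\cap\frac12\bar P$ meets $W'\cap\frac12\bar P'$. By Lelong's lower volume bound, $W\cap\frac34P$ and $W'\cap\frac34P'$ have a common part of volume at least $1/C$. So the conclusion of \eqref{eq:piece} for $W$ gives the hypothesis for $W'$, with $Cb$ in place of $b$. We start at a maximum point of $u$. Since $V$ is connected and has boundedly many pieces, we obtain
\begin{equation}\label{eq:L1}
\int_V(-u)\,\omega^d\le C\ell .
\end{equation}

In each box, choose finitely many projections $p'=p+A\zeta$, with $A$ linear of norm at most $1/10$, such that $\omega^d\le C\sum p'^*(dV)$ on every complex $d$-plane. This is possible by compactness of the Grassmannian. Each $p'|_{V\cap P}$ is a finite cover of bounded degree over $0.7\,\ID^d$.

The trace $T'=p'_*\tilde u$ has $L^1$ norm at most $C\ell$ by \eqref{eq:L1}. The mass of $\ddc T'$ is at most $C\int_V(\omega+\ddc u)\wedge\omega^{d-1}\le C$. Therefore, on $0.65\,\ID^d$, the current $\ddc T'$ has a psh potential $T_0$ with $\|T_0\|_{L^1}\le C$. The pluriharmonic function $T'-T_0$ is bounded by $C\ell$ on $0.6\,\ID^d$. The local Skoda inequality for $T_0$ gives $\int_{0.6\,\ID^d}e^{-\kappa T'}\le e^{C\ell}$ with a uniform $\kappa$. Since $T'\circ p'\le u$, summing over the projections and boxes proves the theorem. \qed

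\subsection{Singular fibers}

\begin{cor}\label{cor:fiber}
Let $\pi:Y'\to Y$ be a surjective holomorphic map from a compact K\"ahler manifold $(Y',\omega')$ to a K\"ahler space. There are $C$ and a definable function $\Lambda\ge2$ such that every fiber $\pi^{-1}(y)$ is a union of at most $C$ closed sets $E$ satisfying
\[
\sup_Eu\le\sup_{B(x,\delta)}u+C\log(\Lambda(y)/\delta)\qquad(x\in E,\ 0<\delta\le1)
\]
for all $k\ge0$ and all bounded $u\in\PSH(k\pi^*\omega_Y+\omega')$.
\end{cor}

\begin{proof}
Let $Z\subset Y$ be an irreducible analytic set. Take K\"ahler resolutions $M_i$ of the components of $\pi^{-1}(Z)$ that dominate $Z$. Outside a proper analytic subset $D\subset Z$, Theorem \ref{thm:skoda} applies to each $M_i\to Z$, and $\pi^{-1}(y)$ is the union of the images $E$ of the components $V$ of their fibers.

The pullback of $u$ to $V$ is $C\omega_{M_i}$-psh. The preimage of $B(x,\delta)$ in $V$ has volume at least $\delta^{2\dim V}/C$. This gives the inequality on $Z\setminus D$, with $\Lambda=1/\dist(\cdot,D)$. Continue with the components of $D$.
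\end{proof}

\section{Potentials in a semiample cone}

In this section we prove the following zeroth order estimate. No curvature assumption on $\omega$ is needed.

\begin{thm}\label{thm:C0}
Let $\theta_1,\dots,\theta_r$ be admissible semiample forms on a compact K\"ahler manifold $X$, and let $a\ge1$. There is $C$ with the following property. Let $K\ge3$, let $\Theta=\sum k_i\theta_i$ with $0\le k_i\le K$, and let $\beta$ be a closed form with $K^{-a}\omega_X\le\beta\le a\omega_X$. Suppose that $\omega=\Theta+\beta+\ddc\Phi$ is K\"ahler and $\omega^n\le K^a\omega_X^n$. Then the envelope
\[
\Psi=\sup\{\psi\in\PSH(\Theta):\psi\le\Phi\}
\]
satisfies $\Phi-C\log K\le\Psi\le\Phi$.
\end{thm}

We put $L=\log K$. An inequality involving a constant $C$ holds {\it generically} if, for every $N$, it holds with some $C=C(N)$ outside a set of volume at most $K^{-N}$. Volumes are taken with respect to the fixed metrics.

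\subsection{The base of a contraction}\label{sec:base}
Let $f:X\to Y$ be a surjective holomorphic map with connected fibers onto a normal compact K\"ahler space of positive dimension. Define $\theta$, $D$ and $\sigma$ as in the introduction, and put $d=n-\dim Y$.

Take a projective resolution $\pi:Y'\to Y$ that is an isomorphism over the smooth locus, with smooth exceptional components $E_j$. Its fibers are connected. For suitable small rational $a_j>0$ and Hermitian metrics, the function $\rho=\sum a_j\log|s_{E_j}|^2$ satisfies
\[
\pi^*\omega_Y+\ddc\rho\ge\omega',\qquad C\log\sigma\le\rho\le0,
\]
for a K\"ahler form $\omega'$ on $Y'$.

Let $\chi$ be a form with local potentials on $Y$. A $\chi$-psh function on $X$ or on $Y'$ is constant on the fibers, so it is a function on $Y$. The two classes of functions coincide. Indeed, there is a smooth modification $X'\to X$ with a holomorphic map $f':X'\to Y'$, and a function on a manifold is psh exactly when its pullback by a proper surjective holomorphic map of manifolds is psh. We denote this common class by $\PSH(\chi)$. In particular $\rho\in\PSH(\theta)$.

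Any function on $Y'$ is also a function on $X\setminus f^{-1}(D)$. By the \L ojasiewicz inequality, the Jacobians of $f$ and $\pi$ are at least $\sigma^C$, and the set $\{\sigma\le\eps\}\subset X$ has volume at most $C\eps^{1/C}$. Hence an inequality that holds generically on $Y'$ also holds generically on $X$.

\begin{lem}\label{lem:average}
There is a function $\rho_1$ on $Y\setminus D$, with $C\log\sigma\le\rho_1\le0$, having the following property. Let $\Phi\in\PSH(\chi+a\omega_X)$ be smooth, and let $v(y)$ be its mean on $f^{-1}(y)$ with respect to $\omega_X^d$. Then $v+a\rho_1$ extends to an element of $\PSH(\chi+Ca\theta)$.
\end{lem}

\begin{proof}
Let $\eta$ be $f'_*(\omega_X^{d+1})$ divided by the volume of a smooth fiber. It is a closed positive $(1,1)$-current on $Y'$. Write $\eta=\eta_0+\ddc\gamma$, with $\eta_0$ smooth and $\gamma\le0$ quasi-psh. Pushing forward $(\chi+a\omega_X+\ddc\Phi)\wedge\omega_X^d$ gives $\chi+a\eta+\ddc v\ge0$. So we can take $\rho_1=\gamma+A\rho$, where $\eta_0\le A\omega'$.

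Off $D$ we have $|\ddc\gamma|\le\sigma^{-C}$. Hence $\gamma$ differs by a bounded amount from its mean over a coordinate ball of radius $\sigma^C$. This mean is at least $C\log\sigma$, by the inequalities of Skoda and Jensen.
\end{proof}

\subsection{A domination principle}
We begin the proof of Theorem \ref{thm:C0}, by induction on $r$. Normalize $\sup\Phi=0$. By Lemma \ref{lem:abp} with $\eps=K^{-C}$, there is a fixed $b$ such that
\begin{equation}\label{eq:abp}
{\rm Vol}\{\psi-\Phi\ge\sup(\psi-\Phi)-1\}>K^{-b}\qquad\text{for all }\psi\in\PSH(\Theta).
\end{equation}
Take $\psi=0$ and apply Skoda's inequality to $\Phi\in\PSH(CK\omega_X)$. We get $\Phi\ge-CKL$. Since constants are $\Theta$-psh,
\begin{equation}\label{eq:crude}
-CKL\le\Psi\le\Phi\le0 .
\end{equation}
If $\Theta=0$, the same argument gives $\Phi\ge-CL$. This settles that case, and in particular the case $r=0$.

Assume that $k=k_r$ is the smallest coefficient, and put $\Theta'=\sum_{i<r}(k_i-k)\theta_i$. Apply the induction hypothesis, with a larger $a$, to
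\[
\frac{\omega}{k+1}=\frac{\Theta'}{k+1}+\frac{k\sum\theta_i+\beta}{k+1}+\ddc\frac{\Phi}{k+1}.
\]
We obtain $\Psi'\in\PSH(\Theta')$ with
\begin{equation}\label{eq:ind}
\Phi-C(k+1)L\le\Psi'\le\Psi\le\Phi .
\end{equation}
If $k\le1$ we are done. So we assume $k\ge1$ and $\Theta\ne0$.

Let $f:X\to Y$ be the Stein factorization of the product of the maps defining the $\theta_i$. The pullback of a K\"ahler class by a finite map is K\"ahler. So we can choose $\omega_Y$ with $\theta=f^*\omega_Y$ cohomologous to $\sum\theta_i$. We use the notation of Section \ref{sec:base}. Note that $\theta_i\le C\theta$, so $\theta$ is admissible.

\begin{lem}\label{lem:dom}
Let $A\ge1$ and $\psi\in\PSH(\Theta+A\theta)$. If $\psi\le\Phi+AL$ outside a set of volume at most $K^{-b}$, then $\psi\le\Psi+C_AL$ everywhere.
\end{lem}

\begin{proof}
After adding a fixed smooth function and increasing $A$, we may assume that $\psi\in\PSH(\Theta+A\sum\theta_i)$. Put $\lambda=k/(k+A)$. Then $\psi'=\lambda\psi+(1-\lambda)\Psi'$ is $\Theta$-psh, and $\psi'\le\Phi+AL$ outside the same set. By \eqref{eq:abp}, $\psi'\le\Phi+AL+1$ everywhere. Hence $\psi'\le\Psi+AL+1$, that is,
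\[
\lambda(\psi-\Psi)\le(1-\lambda)(\Psi-\Psi')+AL+1 .
\]
The right side is at most $C_AL$ by \eqref{eq:ind}, and $\lambda\ge1/(1+A)$.
\end{proof}

\subsection{Bergman functions}
Fix charts $F_\nu$ on $Y$, and put $X_\nu=\{|F_\nu|<4\}\subset X$. Fix $\Omega$ and $A_0\ge1$ with $\Ric(\Omega)\ge-(A_0-1)\theta$. Let $h_\nu$ be the potential of $\Theta+A_0\theta$ formed from fixed local potentials on $Y$. Its Lipschitz constant is at most $CK$. For $W\in\PSH(\Theta+\theta)$ we have
\[
\ddc(W+h_\nu)+\Ric(\Omega)\ge0 .
\]

The open set $X_\nu$ is weakly pseudoconvex and K\"ahler, so it has a complete K\"ahler metric. We use the $L^2$ estimate \cite[Th\'eor\`eme 5.1]{Dem82} for the anticanonical bundle, in the following form. Suppose that $\ddc\varphi+\Ric(\Omega)\ge\Xi$ with $\Xi$ smooth and semipositive, and that $\xi$ is a $\bar\partial$-closed $(0,1)$-form with $\sqrt{-1}\,\bar\xi\wedge\xi\le G\,\Xi$. Then $\bar\partial w=\xi$ has a solution with
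\begin{equation}\label{eq:L2}
\int_{X_\nu}|w|^2e^{-\varphi}\Omega\le\int_{X_\nu}Ge^{-\varphi}\Omega,
\end{equation}
provided that the right side is finite. The next lemma follows Demailly's construction \cite{Dem92}.

\begin{lem}\label{lem:bergman}
For every $W\in\PSH(\Theta+\theta)$ there is a $(\Theta+C\theta)$-psh function $\psi$ such that:
\begin{enumerate}
\item $\psi\ge\log|s|^2-h_\nu-C$ on $\{|F_\nu|\le3\}$, whenever $s$ is holomorphic on $X_\nu$ and $\int_{X_\nu}|s|^2e^{-W-h_\nu}\Omega\le1$;
\item $\psi\le W_\delta+C|\log\delta|$ on $X$ for $0<\delta\le1/K$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $w_\nu$ be the supremum of the functions $\log|s|^2-h_\nu$ in (1). Then $w_\nu+h_\nu$ is the logarithm of a Bergman kernel, so it is psh. The mean value inequality gives (2) for $w_\nu$ on $\{|F_\nu|\le3\}$. By Lemma \ref{lem:glue}, it remains to show that $w_\nu(x)\le w_{\nu'}(x)+C$ when $|F_\nu(x)|\le3$ and $|F_{\nu'}(x)|\le3$.

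On a neighborhood of $f(x)$ of fixed size, $h_{\nu'}-h_\nu=2\,{\rm Re}\,g$ with $g$ holomorphic. Let $\chi$ be a cutoff function of $|F_{\nu'}-F_{\nu'}(x)|$ at a fixed scale, supported in this neighborhood. Solve $\bar\partial w=se^g\bar\partial\chi$ on $X_{\nu'}$ by \eqref{eq:L2}, with
\[
\varphi=W+h_{\nu'}+n\log|F_{\nu'}-F_{\nu'}(x)|^2+|F_{\nu'}|^2,\qquad\Xi=\ddc|F_{\nu'}|^2 .
\]
Since $e^{-\varphi}$ is not integrable at $x$, we have $w(x)=0$. Thus $\chi se^g-w$ is holomorphic, equals $se^g$ at $x$, and has norm at most $C$ for the weight $W+h_{\nu'}$.
\end{proof}

\subsection{The oscillation of the envelope}

\begin{prop}\label{prop:osc}
There is $C$ such that $\Psi$ has oscillation at most $CL$ on every ball of radius $K^{-C}$ in $Y$.
\end{prop}

\begin{proof}
{\bf Step 1. A transform on the resolution.} For a small constant $c>0$, define on $Y'$
\[
U(x)=\inf_{0<\delta\le c/K}\bigl(\Psi_\delta(x)-c\log\delta\bigr)\ \ge\ \Psi(x).
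\]
In a coordinate chart of $Y'$, let $h$ be a potential of $\Theta$ with Lipschitz constant at most $CK$. The function
\[
\inf_{0<\delta\le c/K}\Bigl(\sup_{|\xi|\le\delta}(\Psi+h)(z+\xi)-c\log\delta\Bigr)-h(z)
\]
is $\Theta$-psh by Kiselman's minimum principle \cite{Kis78}. It differs from $U$ by at most $Cc$, with $C$ independent of $c$. This is because the two kinds of balls are comparable and $K\delta\le c$. By Lemma \ref{lem:glue}, there is $\tilde U\in\PSH(Y',\Theta+C_0c\,\omega')$ with $|\tilde U-U|\le C$, where $C_0$ is independent of $c$.

We now fix $c$ so that $c_1=C_0c\le1$ is rational and the measure $\mu=e^{-c_1\rho}\Omega$ on $X$ is finite. This is possible by Skoda's inequality. The density of $\mu$ is comparable to a definable function. Put
\[
W=\tilde U+c_1\rho\in\PSH(\Theta+\theta),
\]
and let $\psi$ be given by Lemma \ref{lem:bergman}.

Apply Lemma \ref{lem:sup} with $\delta$ a large negative power of $K$, using \eqref{eq:crude}. Applied to $\Psi$ on $Y'$, it shows that $U\le\Psi+CL$ generically. Applied to $\max(W,\Psi)$ on $X$, it shows that generically
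\[
\psi\le\max(W,\Psi)+CL\le U+CL .
\]
By Lemma \ref{lem:dom}, we conclude that
\begin{equation}\label{eq:psi}
\psi\le\Psi+CL\quad\text{everywhere.}
\end{equation}

We also record a crude modulus of continuity. With $\eps=\exp(-K^C)$ for a large $C$,
\begin{equation}\label{eq:modulus}
U(x')\ge U(x)-C\qquad\text{if }\dist(x,x')\le\eps .
\end{equation}
Indeed, for $\delta\ge2\eps$ the ball $B(x',\delta)$ contains $B(x,\delta/2)$. For $\delta<2\eps$, the term $\Psi_\delta(x')-c\log\delta$ exceeds $\sup U$ by \eqref{eq:crude}.

{\bf Step 2. Removing the pole.} Let $\Lambda$ be a definable function that works in Lemma \ref{lem:tube} for $(f,\mu)$, in Lemma \ref{lem:tube}(1) for $\pi$, and in Corollary \ref{cor:fiber}. Fix $y\in Y$ and $K_0\ge\max(K,\Lambda(y))$. Put
\[
\ell=\log K_0,\qquad m=\inf_{\pi^{-1}(y)}U\ \ge\ \Psi(y).
\]
Choose $\nu$ with $|F_\nu(y)|<1$, and write $F=F_\nu-F_\nu(y)$ and $h=h_\nu-h_\nu(y)$. Since $|F|$ is comparable to the distance from $y$, we may use the tubes $T(\delta)=\{|F|\le\delta\}\subset X$.

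By \eqref{eq:modulus} and Lemma \ref{lem:tube}(1), there is $\tau$ with $L\le\tau\le K_0^C$ such that, for $\delta_0=e^{-\tau}$,
\begin{equation}\label{eq:weight}
e^{-W-h}\Omega\le Ce^{-m}\mu\quad\text{on }T(\delta_0).
\end{equation}
Let $\chi$ be a cutoff function of $|F|/\delta_0$, equal to $1$ on $T(\delta_0/2)$ and supported in $T(\delta_0)$. Solve $\bar\partial w=\bar\partial\chi$ by \eqref{eq:L2}, with
\[
\varphi=W+h+\Bigl(q(y)+\frac1\tau\Bigr)\log|F|^2+\frac1\tau\log(\delta_0^2+|F|^2),
\qquad\Xi=\frac1\tau\ddc\log(\delta_0^2+|F|^2).
\]
We may take $G=C\tau$ on the support of $\bar\partial\chi$, and $G=0$ elsewhere. Since $\delta_0^{-1/\tau}=e$, Lemma \ref{lem:tube}(2) and \eqref{eq:weight} give
\[
\int_{X_\nu}|w|^2e^{-\varphi}\Omega\le C\tau e^{-m}\delta_0^{-2q(y)}\mu(T(\delta_0))\le K_0^Ce^{-m}.
\]

The function $w$ is holomorphic near the connected compact set $f^{-1}(y)$, so it is constant on it. As $\tilde U$ is bounded, $e^{-\varphi}\Omega$ dominates a positive multiple of $|F|^{-2q(y)-2/\tau}\mu$. By the lower bound in Lemma \ref{lem:tube}(2), this measure has infinite mass on every tube. Hence $w=0$ on $f^{-1}(y)$. The holomorphic function $s=\chi-w$ therefore satisfies
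\begin{equation}\label{eq:s}
s=1\ \text{ on }f^{-1}(y),\qquad\int_{X_\nu}|s|^2e^{-W-h}\Omega\le K_0^Ce^{-m}.
\end{equation}
By Lemma \ref{lem:bergman}(1) and \eqref{eq:psi},
\begin{equation}\label{eq:key}
m+\log|s|^2-h\le\Psi+C\ell\qquad\text{on }\{|F_\nu|\le3\}.
\end{equation}
Evaluating on the fiber gives $m\le\Psi(y)+C\ell$.

{\bf Step 3. The upper bound near $y$.} Suppose that $x\in\pi^{-1}(y)$ and $U(x)\le\Psi(y)+A\ell$. Choose $\delta\le c/K$ with
\[
\Psi_\delta(x)-c\log\delta\le\Psi(y)+A\ell+1 .
\]
Since $\Psi_\delta(x)\ge\Psi(y)$, we have $\delta\ge K_0^{-C_A}$. Testing the definition of $U$ with the radius $\delta/2$ gives
\begin{equation}\label{eq:ball}
U\le\Psi(y)+A\ell+2\quad\text{on }B(x,\delta/2).
\end{equation}
Corollary \ref{cor:fiber}, applied to $\tilde U$, now gives $U\le\Psi(y)+C_A\ell$ on each of the sets $E$ that contains $x$.

Step 2 supplies a starting point $x$. The fiber is connected and is a union of boundedly many closed sets $E$. Hence $U\le\Psi(y)+C\ell$ on all of $\pi^{-1}(y)$. By \eqref{eq:ball} and Lemma \ref{lem:tube}(1), there is $\delta_1=K_0^{-C}\le1/K$ such that
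\begin{equation}\label{eq:upper}
\Psi\le U\le\Psi(y)+C\ell\quad\text{over }\{|F|\le\delta_1\}.
\end{equation}

{\bf Step 4. The lower bound near $y$.} By \eqref{eq:upper} and $m\ge\Psi(y)$, we have $W+h\le m+C\ell$ on $T(\delta_1)$. So \eqref{eq:s} gives $\int_{T(\delta_1)}|s|^2\Omega\le K_0^C$. This tube contains the $\delta_1/C$-neighborhood of $f^{-1}(y)$ in the manifold $X$. By the Cauchy estimates, $|s|\ge1/2$ on the $K_0^{-C}$-neighborhood of the fiber. By Lemma \ref{lem:tube}(1), the same holds on a tube of radius $K_0^{-C}$, with a larger $C$. On that tube, \eqref{eq:key} gives $\Psi\ge\Psi(y)-C\ell$.

We have found constants $C,N$ such that
\[
|\Psi-\Psi(y)|\le C\log K_0\quad\text{on }B(y,2K_0^{-N}),\qquad\text{whenever }K_0\ge\max(K,\Lambda(y)).
\]
By Lemma \ref{lem:net}, every ball of radius $K^{-NN'}$ lies in a ball of this kind with $K_0\le K^{N'}$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:C0}}
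Let $v$ be the fiberwise mean of $\Phi$. On each smooth fiber, $\Phi$ is $a\omega_X$-psh. By Theorem \ref{thm:skoda} and Jensen's inequality, $v$ is within $C|\log\sigma|$ of the fiberwise supremum of $\Phi$. By the same theorem and the coarea formula, $\Phi$ is generically within $CL$ of this supremum. Since $|\log\sigma|\le CL$ generically, we obtain
\[
|\Phi-(v+a\rho_1)|\le CL\quad\text{generically.}
\]
Lemmas \ref{lem:average} and \ref{lem:dom} give $v+a\rho_1\le\Psi+CL$. Hence $\Phi\le\Psi+CL$ generically.

Let $x\in X$, and let $B$ be a coordinate ball about $x$ of radius $K^{-C}\le1/K$. By Proposition \ref{prop:osc}, we may assume that $\Psi\le\Psi(x)+CL$ on $B$. Take the exceptional set above to have volume at most $K^{-2}{\rm Vol}(B)$. By \eqref{eq:crude}, we get $\av_B(\Phi-\Psi)\le CL$. Since $\Phi$ is $CK\omega_X$-psh, the submean inequality gives
\[
\Phi(x)\le\av_B\Phi+C\le\Psi(x)+CL .
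\]
This completes the induction. \qed

\section{Polynomial estimates on semiample cones}

In this section we deduce Theorems \ref{thm:ricci} and \ref{thm:main}, and Corollary \ref{cor:degree}.

\begin{lem}\label{lem:C2}
Let $\omega=\Theta+\beta+\ddc\Phi$ be K\"ahler, with $\beta\ge a^{-1}\omega_X$ and $\Ric(\omega)\ge-R\omega-a\omega_X$, where $R\ge0$. If $\psi\in\PSH(\Theta)$ and $\psi\le\Phi$, then
\[
\tr_\omega\omega_X\le C(1+R)\,e^{C(\Phi-\psi)},
\]
where $C$ depends only on $(X,\omega_X)$ and $a$.
\end{lem}

\begin{proof}
Put $H=\tr_\omega\omega_X$. The Chern--Lu inequality gives $\Delta_\omega\log H\ge-R-BH$, with $B$ depending only on $\omega_X$ and $a$. Let $A=a(B+1)$. The function $\log H-A(\Phi-\psi)$ is upper semicontinuous, so it attains its maximum.

At a maximum point, the smooth function $\Phi-A^{-1}\log H$ touches $\psi$ from above, up to a constant. Hence $\Theta+\ddc(\Phi-A^{-1}\log H)\ge0$ there. Taking the trace gives
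\[
0\le A(n-\tr_\omega\beta)+R+BH\le An+R-H .
\]
So the maximum is at most $\log(An+R)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:ricci}]
Write $\alpha=\sum b_i[\theta_i]$ with $b_i\ge0$ and $\theta_i\ne0$. Intersecting with $[\omega_X]^{n-1}$ shows that $b_i\le C$. Fix $0<\eps\le1$ with $\eps\sum\theta_i\le\omega_X/2$, and let $I=\{i:b_i\ge\eps t\}$. Then $\sum_{i\in I}b_i[\theta_i]\ge\frac t2[\omega_X]$, so $\sum_{i\in I}[\theta_i]$ is a K\"ahler class. For each of the finitely many possible sets $I$, fix a K\"ahler form $\beta_I$ in this class. We can write
\[
\omega/(\eps t)=\sum k_i\theta_i+\beta_I+\ddc\Phi,\qquad0\le k_i\le C/t .
\]
Theorem \ref{thm:C0} with $K=C/t$, followed by Lemma \ref{lem:C2} with $\psi=\Psi$, gives $\omega\ge t^N\omega_X$. The upper bound follows from this and from $\omega^n\le t^{-a}\omega_X^n$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
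The form $\omega_\alpha^n$ is a bounded multiple of a fixed Ricci-flat volume form. So Theorem \ref{thm:ricci} gives the metric bounds.

We apply the interior estimates of Sherman and Weinkove \cite[Theorem 1.1]{SW12} to a stationary K\"ahler--Ricci flow. They state that a Ricci-flat K\"ahler metric with $R^{-1}\ddc|z|^2\le\omega\le R\,\ddc|z|^2$ on a fixed ball satisfies
\begin{equation}\label{eq:SW}
|\nabla^j\Rm|^2\le C_jR^{4(j+2)}
\end{equation}
on the ball of half the radius. This gives the curvature bounds. The metric bounds also give polynomial lower bounds for the volumes of balls of polynomial radius. The injectivity radius bound then follows from \cite{CGT82}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:degree}]
Automorphisms preserve degrees and induce isometries between the corresponding Ricci-flat metrics. So we may assume that $c_1(\CL)=\sum_{i\in I}b_i\alpha_i$, where $b_i>0$ and the $\alpha_i\ne0$ are among the given integral generators. Put
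\[
\alpha'=\sum_{i\in I}(b_i-\lceil b_i\rceil+1)\,\alpha_i .
\]
This class is integral and bounded, so it has finitely many possible values. It is ample, since it dominates a positive multiple of $c_1(\CL)$. Moreover $c_1(\CL)-\alpha'$ is nef, and
\[
\CL^n\ge\alpha'^{\,n-1}\cdot\CL\ge\lceil b_i\rceil-1 .
\]
Thus $C^{-1}[\omega_X]\le c_1(\CL)\le C\CL^n[\omega_X]$. Now rescale and apply Theorem \ref{thm:main}.
\end{proof}

\section{Uniform estimates near the singular fibers}

In this section we prove Theorem \ref{thm:weight}. Put $k=1/t$ and $m=\dim Y$, and write
\[
\omega=k\omega_t=k\theta+\omega_X+\ddc\Phi,\qquad\hat\omega=k\theta+\omega_X .
\]
We may assume that $k$ is large. Since $\theta^{m+1}=0$, we have $\omega^n\le Ck^m\omega_X^n$. We also use the known estimate $\omega\ge2\eps k\theta$, for a fixed small $\eps>0$ \cite{Tos10,TWY18}. It follows from the Schwarz lemma and the uniform bound on the oscillation of $\Phi/k$ \cite{EGZ08,DP10}.

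Theorem \ref{thm:main} already gives the required estimates with $t$ in place of $\sigma+t$. So it suffices to prove
\begin{equation}\label{eq:goal}
\sigma^C\hat\omega\le\omega\le\sigma^{-C}\hat\omega,\qquad|\Rm(\omega)|\le\sigma^{-C}.
\end{equation}

\subsection{Rescaled charts}
Let $x_0$ be a point with $\sigma_0=\sigma(x_0)>0$. By the \L ojasiewicz inequality and the implicit function theorem, there are coordinates $(y,\zeta)$ on a polydisc of radius $2\sigma_0^{N_0}$ about $x_0$, for a fixed $N_0$, with the following properties. The map $f$ is the projection to $y$, and $\sigma$ is comparable to $\sigma_0$. The forms $\omega_X$ and $\theta$ are comparable to $\ddc(|y|^2+|\zeta|^2)$ and $\ddc|y|^2$, up to factors $\sigma_0^{\pm C}$.

We call $x_0$ {\it far} if $k^{-1/2}\le\sigma_0^{N_0}$. In that case, use the coordinates $z=(k^{1/2}y,\sigma_0^{-N_0}\zeta)$. Near the closed unit ball we have
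\begin{equation}\label{eq:chart}
\sigma_0^C\,\ddc|z|^2\le\hat\omega\le\sigma_0^{-C}\ddc|z|^2,\qquad\omega^n\le\sigma_0^{-C}(\ddc|z|^2)^n .
\end{equation}
If $x_0$ is not far, then $k\le\sigma_0^{-2N_0}$, and \eqref{eq:goal} holds at $x_0$ by Theorem \ref{thm:main}.

\subsection{Proof of Theorem \ref{thm:weight}}
Apply Lemma \ref{lem:glue} to the functions $\log\sum|g_j|^2$, where the $g_j$ are local generators of the ideal of $D$. After subtracting a constant, we obtain $\rho_2\in\PSH(C\theta)$ with $C\log\sigma\le\rho_2\le\log\sigma$. Let $v$ be the fiberwise mean of $\Phi$, and put
\[
\psi=v+\rho_1+A\rho_2,
\]
where $A$ is a large constant to be chosen. Since $\Phi\in\PSH((1-2\eps)k\theta+\omega_X)$, Lemma \ref{lem:average} shows that $\psi\in\PSH((1-\eps)k\theta)$ once $k$ is large in terms of $A$. By Theorem \ref{thm:skoda},
\begin{equation}\label{eq:above}
\Phi-\psi\le C_A|\log\sigma| .
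\end{equation}

We claim that $\Phi-\psi\ge-1$ for a suitable $A$. The constants in the proof of this claim do not depend on $A$. The envelope in Theorem \ref{thm:C0} is constant on the fibers, so that theorem gives $|\Phi-v|\le C\log k$. Hence
\begin{equation}\label{eq:below}
\Phi-\psi\ge\Phi-v+A|\log\sigma|\ge-C\log k+A|\log\sigma| .
\end{equation}
In particular, $\Phi-\psi$ attains its minimum at a point $x_0$ with $\sigma_0>0$. If $x_0$ is not far, then $\log k\le2N_0|\log\sigma_0|$, and the claim follows from \eqref{eq:below} for large $A$.

If $x_0$ is far, apply Lemma \ref{lem:abp} in the chart \eqref{eq:chart}, with $\chi=(1-\eps)k\theta$ and $\beta=\eps k\theta+\omega_X$. The set where $\Phi-\psi\le\min(\Phi-\psi)+1$ has measure at least $\sigma_0^C$ in this chart. By Fubini's theorem, it meets some fiber in a set of volume at least $\sigma_0^C$. By Theorem \ref{thm:skoda}, it contains a point where $\Phi-v\ge-C|\log\sigma|$. At this point $\Phi-\psi\ge0$ for large $A$, by the first inequality in \eqref{eq:below}. This proves the claim.

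Lemma \ref{lem:C2}, applied to $\psi-1$, and \eqref{eq:above} now give $\omega\ge\sigma^C\omega_X$. Together with $\omega\ge2\eps k\theta$, this is the lower bound in \eqref{eq:goal}. On the chart at a far point, the upper bound follows from \eqref{eq:chart}, and the curvature bound follows from \eqref{eq:SW}. This proves \eqref{eq:goal} and the theorem. \qed

\end{document}
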